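\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ep}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newenvironment{proof}{\begin{trivlist}\item[]{\em Proof:}}{\hfill$\Box$\end{trivlist}}
\newenvironment{proofthm}{\begin{trivlist}\item[]{\em Proof of the Theorem:}}{\hfill$\Box$\end{trivlist}}

\begin{document}

\title{The curvature conditions preserved by the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the open pointwise curvature conditions that the Ricci flow preserves on closed manifolds, proving in particular the converse of Hamilton's maximum principle. We deduce that positive sectional curvature, positive Ricci curvature and quarter pinching can each be lost in finite time on every closed manifold of dimension at least four that admits them, and that the K\"ahler--Ricci flow preserves neither sign of the holomorphic sectional curvature in complex dimension at least two.
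\end{abstract}

\section{Introduction}

The aim of this article is to decide which pointwise conditions on the curvature of a closed manifold survive under the Ricci flow. This flow, introduced by Hamilton in \cite{H1}, deforms a Riemannian metric on an $n$-dimensional manifold $M$ according to
\[
\partial_t g=-2\Ric(g).
\]
Many of its geometric applications start from a condition that is known to be preserved.

Let $\cR$ be the Euclidean space of algebraic curvature tensors on $\R^n$, with the sign chosen so that $R_{ijij}$ is a sectional curvature. In orthonormal frames that evolve by $\partial_te_i=\Ric(e_i)$, the curvature of a Ricci flow satisfies
\begin{equation}\label{pde}
\partial_t\Rm=\Delta\Rm+Q(\Rm),
\end{equation}
where
\[
Q(R)_{ijkl}=\sum_{p,q}\big(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\big)
\]
(see \cite{H2,Br}). By a \emph{curvature condition} we mean an open $O(n)$-invariant set $\cC\subset\cR$. We call it \emph{connected} if $\cC/O(n)$ is connected, as happens whenever $\cC$ is convex. A metric \emph{satisfies} $\cC$ if its curvature, written in any orthonormal frame at any point, lies in $\cC$. The condition is \emph{preserved on $M$} if every Ricci flow on $M$ that satisfies it initially keeps doing so for as long as it exists.

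The basic tool for proving preservation is Hamilton's maximum principle \cite{H2}. It says that a convex condition is preserved on closed manifolds if it is invariant, forward in time, under the reaction equation
\begin{equation}\label{ode}
\frac{dR}{dt}=Q(R).
\end{equation}
This principle underlies the work of B\"ohm and Wilking on positive curvature operators \cite{BW2}, that of Brendle and Schoen \cite{BS} and Nguyen \cite{Ng} on isotropic curvature, and Wilking's general construction of invariant cones \cite{Wi}. Beitz \cite{Be} observed that the second Bianchi identity allows convexity to be weakened to a property she called Bianchi-convexity.

Much less is known in the opposite direction. For a reaction--diffusion system, invariance under the reaction is necessary because one can take data that are constant in space (see \cite{CCS} for the full theory). This argument does not apply to \eqref{pde}, since only locally symmetric spaces have parallel curvature. For closed sets the conclusion can even be false. If $n\ge4$, the convex set $\{\Ric=0,\ |R|\le1\}$ is preserved, because Ricci-flat metrics do not move, but it is not invariant under \eqref{ode}, as the tensor $W$ of Section 2 shows.

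Failure of preservation has therefore been proved one example at a time. Ni \cite{Ni} and Knopf \cite{Kn} found complete noncompact manifolds that lose nonnegative sectional and Ricci curvature, respectively. M\'aximo \cite{Ma} showed that nonnegative Ricci curvature can be lost on a closed four-manifold. Homogeneous metrics that lose positive sectional curvature were found by B\"ohm and Wilking in dimension 12 \cite{BW1}, by Cheung and Wallach in dimensions 6, 12 and 24 \cite{CW}, and by Gonz\'alez-\'Alvaro and Zarei in dimensions 7 and 13 \cite{GZ}. Bettiol and Krishnan \cite{BK1,BK2} settled dimension four with cohomogeneity one metrics on $S^4$ and $\mathbb{CP}^2$. All these examples rely on a large symmetry group. As far as we know, they left open whether positive sectional curvature is preserved in dimension five, or on the spheres $S^n$ with $n\ge5$, and no general converse of the maximum principle was available.

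We prove the following results.
\begin{itemize}
\item A connected curvature condition that is satisfied by some metric on a closed manifold $M$ is preserved on $M$ if and only if it is invariant under \eqref{ode} and Bianchi-convex. The answer is thus independent of $M$, and for convex conditions Hamilton's criterion is necessary as well as sufficient.

\item For $n\ge4$, positive scalar curvature is the only proper convex cone that is implied by positive sectional curvature and is preserved. Every other one, such as positive sectional or Ricci curvature, can be lost on every closed manifold that admits it. The same holds for quarter pinching when $n\ge4$, and for negative sectional curvature when $n\ge3$.

\item For $n\ge4$, positively curved metrics that are almost isometric to the round sphere can develop arbitrarily negative sectional curvature in arbitrarily short time.

\item In complex dimension at least two, each sign of the holomorphic sectional curvature can be lost in every K\"ahler class that admits it.
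\end{itemize}

The strategy is taken from the proof by Castro, C\'ordoba, G\'omez-Serrano and Mart\'in Zamora \cite{CCGM} that $\alpha$-patches can lose convexity. They choose a curve whose curvature degenerates at exactly one point, determine the sign of its time derivative there, and run the equation a short time in both directions. First variations at degenerate metrics also appear in \cite{Ma,BK1,BK2}. Here there are two difficulties. We must build, on an arbitrary manifold, a metric that touches $\partial\cC$ at a single point so gently that diffusion does not push it back inside. We must also replace the backward evolution, which the Ricci flow does not have, by a finite-dimensional fixed point argument.

The plan of the paper is the following. Section 2 contains explicit computations with \eqref{ode}. Section 3 shows that our criterion is sufficient, and Section 4 that it is necessary. The Riemannian consequences are drawn in Section 5, and Section 6 deals with K\"ahler metrics.

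\section{The reaction equation}

To see which conditions should be expected to fail, we first look at \eqref{ode} by itself. If an open set is invariant, so is its closure. We use the classical tangency criterion \cite{H2}: a closed convex set $\cK$ is invariant under a smooth vector field $X$ if and only if $\psi(X(R))\ge0$ whenever a linear functional $\psi$ attains its minimum over $\cK$ at $R$.

For $0<\delta<1$, a tensor is \emph{$\delta$-pinched} if its sectional curvatures satisfy $K(\pi)>\delta K(\pi')$ for all planes $\pi,\pi'$. These tensors form an open convex cone.

\begin{lemma}\label{examples}
The cone of $\delta$-pinched tensors is not invariant under \eqref{ode} if $2\delta<n-3$. The cone of tensors with negative sectional curvature is not invariant if $n\ge3$.
\end{lemma}

\begin{proof}
Consider tensors whose curvature operator is diagonal in the basis $e_i\wedge e_j$, and write $K_{ij}=R_{ijij}$. Their sectional curvatures lie between the smallest and the largest $K_{ij}$, and
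\[
Q(R)_{ijij}=2K_{ij}^2+2\sum_{p\ne i,j}K_{ip}K_{jp}.
\]
For the first claim take $K_{ij}=\delta$ if $\{i,j\}$ meets $\{3,4\}$, and $K_{ij}=1$ otherwise. This tensor lies in the closed cone. The functional $R_{3434}-\delta R_{1212}$ is nonnegative on the cone and vanishes at this tensor, while
\begin{align*}
Q(R)_{3434}-\delta Q(R)_{1212}&=2(n-1)\delta^2-2\delta(n-3+2\delta^2)\\
&=-2\delta(1-\delta)(n-3-2\delta)<0.
\end{align*}
For the second claim take $K_{12}=0$ and all other $K_{ij}=-1$. Then $Q(R)_{1212}=2(n-2)>0$.
\end{proof}

The next lemma rests on the fact, due to Richard and Seshadri \cite{RS}, that an invariant cone containing a nonzero Weyl tensor is very rigid. We include a complete proof.

\begin{lemma}\label{cones}
Let $n\ge4$, and let $\cC$ be a curvature condition that is a convex cone and contains all tensors of positive sectional curvature. If $\cC$ is invariant under \eqref{ode}, then $\cC=\{\scal>0\}$ or $\cC=\cR$.
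\end{lemma}

\begin{proof}
Let $\cK$ be the closure of $\cC$. It suffices to show that $\cK\supset\{\scal\ge0\}$.

We will use twice that a closed convex $O(n)$-invariant cone containing a nonzero element of a nontrivial irreducible subspace contains that whole subspace. Otherwise some nonzero functional on the subspace would be nonnegative on the orbit of the element. Its average over the orbit is zero, so it would vanish on the orbit, which spans the subspace.

On $\R^4$, let $\mathcal I$ be the tensor of constant curvature one. Write the Fubini--Study tensor, with sectional curvatures in $[1,4]$, as $2\mathcal I+W$. Then $W$ is a Weyl tensor with sectional curvatures in $[-1,2]$. By \eqref{pde}, a symmetric space with $\Ric=\lambda g$ has $Q(R)=2\lambda R$. Moreover $Q(a\mathcal I+bW)=a^2Q(\mathcal I)+b^2Q(W)$, since $W$ is Ricci-flat \cite[Lemma 2.1]{BW2}. Applying these facts to $S^4$ and $\mathbb{CP}^2$ gives
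\[
Q(a\mathcal I+bW)=6a^2\,\mathcal I+12b^2\,W.
\]
This identity persists when both tensors are extended by zero to $\R^n$. The tensor $\mathcal I+W$ has nonnegative sectional curvature, so the solution
\[
(1-6t)^{-1}\mathcal I+(1-12t)^{-1}W
\]
of \eqref{ode} stays in $\cK$. Multiplying by $1-12t$ and letting $t\to1/12$, we get $W\in\cK$. The Weyl tensors form an irreducible $O(n)$-module, so $\cK$ contains all of them.

Hence $\cK=\Ric^{-1}(\cK')$, where $\cK'$ is a closed convex cone of symmetric matrices with the identity $I$ in its interior. Put $(\widehat Wh)_{ik}=\sum_{j,l}W_{ijkl}h_{jl}$. Suppose that $\psi$ attains its minimum over $\cK'$ at $h=\Ric(R)$. We apply the tangency criterion at $R+sW$, using the identity $\Ric(Q(R))_{ik}=2\sum_{j,l}R_{ijkl}\Ric(R)_{jl}$. This gives
\[
\psi\big(\Ric(Q(R))\big)+2s\,\psi(\widehat Wh)\ge0\qquad\text{for all }s\in\R.
\]
Thus $\psi(\widehat Wh)=0$, and $\cK'$ is invariant under $e^{s\widehat W}$ for every real $s$.

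The operator $\widehat W$ is symmetric and nonzero, and it annihilates $I$. It therefore has a traceless eigenvector $h_0$ with eigenvalue $\mu\ne0$. For small $\ep>0$ we have $I+\ep h_0\in\cK'$, so $I+\ep e^{s\mu}h_0\in\cK'$ for all $s$, and hence $h_0\in\cK'$. By irreducibility $\cK'$ contains all traceless matrices, and with them all matrices of nonnegative trace.
\end{proof}

\section{Preserved conditions}

In this section we formulate the criterion and prove that it is sufficient. Since $\partial\cC$ need not be smooth, we describe it through functions that touch it from inside.

A \emph{test function} at $R\in\partial\cC$ is a smooth function $F$, defined near $R$, such that
\[
F(R)=0,\qquad dF_R\ne0,\qquad \{F>0\}\subset\cC.
\]
A \emph{Bianchi tuple} is an element $T=(T_1,\dots,T_n)\in\cR^n$ with
\[
(T_a)_{ijkl}+(T_i)_{jakl}+(T_j)_{aikl}=0.
\]
The components of $\nabla\Rm$ at a point form such a tuple. We call $\cC$ \emph{Bianchi-convex} if
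\begin{equation}\label{bianchi}
\sum_a d^2F_R(T_a,T_a)\le0
\end{equation}
for every $R\in\partial\cC$, every test function $F$ at $R$, and every Bianchi tuple with $dF_R(T_a)=0$ for all $a$. For a domain with smooth boundary this is the notion of \cite{Be}.

Part (a) of the following lemma is the invariance criterion of Bony \cite{Bo}, applied to the complement of $\cC$.

\begin{lemma}\label{test}
Let $\cC$ be a curvature condition.
\begin{enumerate}
\item[(a)] $\cC$ is invariant under \eqref{ode} if and only if $dF_R(Q(R))\ge0$ for every $R\in\partial\cC$ and every test function $F$ at $R$.
\item[(b)] If $F$ is a test function at $R$, then $dF_R$ vanishes on the tangent space $\mathfrak{so}(n)\cdot R$ to the orbit of $R$.
\item[(c)] If $\cC$ is convex and $F$ is a test function at $R$, then $dF_R$ is, up to a positive factor, the only nonzero functional that attains its minimum over $\overline\cC$ at $R$. In particular, convex conditions are Bianchi-convex.
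\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $dF_R(Q(R))<0$, the solution through $R$ lies in $\{F>0\}\subset\cC$ just before it reaches $R\notin\cC$. So $\cC$ is not invariant.

Conversely, assume the inequality. Let $S(t)$ be a solution on a compact time interval, and let $d(t)$ be its distance to $\cR\setminus\cC$. Consider a time at which $d$ is positive and differentiable. Let $R$ be a nearest point of the complement and $\nu=(S-R)/d$. The function $d^2-|\cdot-S|^2$ is a test function at $R$, so
\[
d'=\langle\nu,Q(S)\rangle\ge\langle\nu,Q(S)-Q(R)\rangle\ge-Ld,
\]
where $L$ is a local Lipschitz constant of $Q$. Hence $d$ stays positive.

(b) The orbit of $R$ is disjoint from $\cC$, so the restriction of $F$ to it has a maximum at $R$.

(c) Let $\psi\neq0$ attain its minimum over $\overline\cC$ at $R$. Such a functional exists by convexity. If $dF_R(E)>0$, then $R+sE\in\cC$ for small $s>0$, and so $\psi(E)>0$. Thus $\psi$ is a positive multiple of $dF_R$. It follows that $F\le0$ on the hyperplane $R+\ker dF_R$, which gives \eqref{bianchi}.
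\end{proof}

The next theorem is a version for arbitrary open sets of the maximum principles of Hamilton and Beitz. The use of the distance to the boundary follows Evans \cite{Ev}.

\begin{thm}\label{suff}
A curvature condition that is invariant under \eqref{ode} and Bianchi-convex is preserved on every closed manifold.
\end{thm}

\begin{proof}
We may assume $\cC\ne\cR$. Let $g(t)$ be a Ricci flow on $[0,t_1]$ that satisfies $\cC$ for $t<t_1$, and let $D(x,t)$ be the distance from $\Rm(x,t)$ to $\cR\setminus\cC$. Let $L$ be a Lipschitz constant of $Q$ on a ball containing all these tensors and their nearest points in the complement. We claim that
\[
e^{(L+1)t}D(x,t)\ge\min_M D(\cdot,0)\qquad\text{for }t<t_1.
\]
By continuity, this shows that $\cC$ still holds at $t_1$, which proves the theorem.

If the claim fails, then for some $t_2<t_1$ the left side attains its minimum over $M\times[0,t_2]$ at a point $(p,t_0)$ with $t_0>0$. At time $t_0$ take normal coordinates $x$ at $p$, and let $S(x)\in\cR$ be the curvature in a frame that is parallel along radial geodesics. Let $R$ be a point of the complement nearest to $S(0)$, and put
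\[
d=|S(0)-R|,\qquad \nu=\frac{S(0)-R}{d},\qquad T_a=\partial_aS(0),\qquad B_{ab}=\langle\nu,\partial_a\partial_bS(0)\rangle .
\]
Then $T$ is a Bianchi tuple and $\tr B=\langle\nu,\Delta\Rm\rangle$. We regard $T$ as the linear map $x\mapsto\sum x^aT_a$.

By minimality, the open ball of radius $d$ about $S(x)$ lies in $\cC$ for all small $x$. In particular $|S(x)-R|^2$ has a minimum at $x=0$. Therefore $\langle\nu,T_a\rangle=0$ for all $a$, and $B\ge0$ on $\ker T$.

We now show that $\tr B\ge0$. For $\ep>0$, the form $B_\ep=B+\ep I$ is positive definite on $\ker T$. Let $\Pi$ be the projection along $\ker T$ onto its $B_\ep$-orthogonal complement. Then $T\Pi=T$ and $B_\ep(x,x)\ge B_\ep(\Pi x,\Pi x)$. Choose a linear map $\ell:\cR\to\R^n$ with $\ell T=\Pi$, and define
\[
F(R+E)=\langle\nu,E\rangle-\frac12B_\ep(\ell E,\ell E)-\frac1d|E-T\ell E|^2 .
\]
With $x=\ell E$, Taylor's formula gives, for small $E$,
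\begin{align*}
|R+E-S(x)|^2&\le d^2-2d\langle\nu,E\rangle+dB(x,x)+2|E-Tx|^2+O(|x|^3)\\
&\le d^2-2dF(R+E).
\end{align*}
So $F>0$ implies $R+E\in\cC$, and $F$ is a test function at $R$. By \eqref{bianchi},
\[
\tr B_\ep\ge\sum_aB_\ep(\Pi e_a,\Pi e_a)=-\sum_ad^2F_R(T_a,T_a)\ge0 .
\]
Letting $\ep\to0$ we obtain $\tr B\ge0$.

Lemma \ref{test}(a) gives $\langle\nu,Q(R)\rangle\ge0$. Hence \eqref{pde} yields $\langle\nu,\partial_t\Rm\rangle\ge-Ld$ at $(p,t_0)$. On the other hand, for $t\le t_0$,
\[
|\Rm(p,t)-R|\ge D(p,t)\ge d\,e^{(L+1)(t_0-t)},
\]
with equality at $t_0$. This forces $\langle\nu,\partial_t\Rm\rangle\le-(L+1)d$, a contradiction.
\end{proof}

\section{Loss of curvature conditions}

We now come to the main result.

\begin{thm}\label{main}
Let $\cC$ be a connected curvature condition that is not invariant under \eqref{ode}, or is not Bianchi-convex. Let $g$ be a metric satisfying $\cC$ on a closed manifold $M$. Then there is a metric on $M$ that satisfies $\cC$ and whose Ricci flow fails to satisfy $\cC$ at some positive time. It can be taken equal to $g$ outside any given ball, and arbitrarily close to $g$ in $C^1$. If $\cC$ is convex, it can be chosen so that the curvature leaves $\overline\cC$.
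\end{thm}

Under these hypotheses we can fix a point $R\in\partial\cC$, a test function $F$ at $R$ with differential $\phi=dF_R$, a Bianchi tuple $T$ with $\phi(T_a)=0$, and a number $\ep>0$ such that
\begin{equation}\label{sign}
\phi(Q(R))-\sum_ad^2F_R(T_a,T_a)+2n\ep<0 .
\end{equation}
In the first case we use Lemma \ref{test}(a) and take $T=0$. In the second we multiply a tuple violating \eqref{bianchi} by a large constant.

For a metric $\gamma$ near $0\in\R^n$, let $S[\gamma](x)\in\cR$ be its curvature in the orthonormal frame $\gamma^{-1/2}\partial_i$. Then $S[\gamma]=\Psi(\gamma,\partial\gamma,\partial^2\gamma)$ for a smooth function $\Psi$, and $\Psi(I,0,\partial^2h)=\cL h$, where
\[
(\cL h)_{ijkl}=\frac12\big(\partial_j\partial_kh_{il}+\partial_i\partial_lh_{jk}-\partial_i\partial_kh_{jl}-\partial_j\partial_lh_{ik}\big).
\]
We say that $\gamma$ is \emph{normalized} if $\gamma=I+O(|x|^2)$. For $E\in\cR$ put
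\[
(q_E)_{ij}=-\frac13\sum_{k,l}E_{ikjl}x^kx^l,\qquad\text{so that}\qquad\cL q_E=E .
\]
In particular $\phi\circ\cL\ne0$. We can therefore fix a constant symmetric matrix $b$ for which the scalar operator
\[
Pu=\phi\big(\cL(ub)\big)
\]
is nonzero. This operator is homogeneous of order two and has constant coefficients. Finally, $B_r$ denotes the coordinate ball of radius $r$, and $\chi$ is a smooth function supported in $B_1$ and equal to one on $B_{1/2}$.

Three lemmas are needed. The first gives a local model that touches $\partial\cC$ gently.

\begin{lemma}\label{model}
There is a normalized metric $g_1$ near the origin such that
\[
S[g_1]=R+\sum_ax^aT_a+O(|x|^2),\qquad F(S[g_1])=\ep|x|^2+O(|x|^3).
\]
\end{lemma}

\begin{proof}
Let $c=\frac12\sum_ax^aq_{T_a}$, the usual cubic term of a metric in normal coordinates. Writing $T_w=\sum w^aT_a$, we compute
\[
(\cL c)(u,v,u,v)=\frac12\big(T_x(u,v,u,v)+T_u(x,v,u,v)+T_v(u,x,u,v)\big).
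\]
By the Bianchi identity, the last two terms in the bracket add up to the first. Hence $\cL c=T_x$, and $g_0=I+q_R+c$ has the first property. Since $\phi(T_a)=0$, we have $F(S[g_0])=\omega(x)+O(|x|^3)$ for some quadratic form $\omega$.

The operator $P$ maps homogeneous quartic polynomials onto quadratic forms. Indeed, for the inner product $(u,v)\mapsto u(\partial)v$ on homogeneous polynomials, its adjoint is multiplication by its symbol, which is injective. Choose a quartic $u$ with $Pu=\ep|x|^2-\omega$, and set $g_1=g_0+ub$. Then $S[g_1]=S[g_0]+\cL(ub)+O(|x|^3)$, and both properties follow.
\end{proof}

The second lemma is a case of the local flexibility principle of Gromov \cite{Gr} and B\"ar and Hanke \cite{BH}. In this case it has a short direct proof.

\begin{lemma}\label{glue}
Let $\gamma,\gamma'$ be normalized metrics such that $S[\gamma](0)$ and $S[\gamma'](0)$ lie in the same component of $\cC$. On every sufficiently small ball about the origin there is a metric that satisfies $\cC$, equals $\gamma$ near the boundary and equals $\gamma'$ near the origin. It can be taken arbitrarily close to $\gamma$ in $C^1$.
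\end{lemma}

\begin{proof}
The map $q\mapsto\cL q$, from homogeneous quadratic tensors to $\cR$, is linear and onto. The preimage of a component of $\cC$ is therefore open and connected. Join the quadratic Taylor terms of $\gamma$ and $\gamma'$ by a path in this preimage. Along the path, $\cL q$ stays at a positive distance from $\cR\setminus\cC$.

Given $\theta>0$, choose points $q_0,\dots,q_N$ on the path with $|\partial^2(q_{j+1}-q_j)|\le\theta$, and normalized metrics $\gamma_0=\gamma,\gamma_1,\dots,\gamma_N=\gamma'$ with these quadratic terms. On $B_r$, the metric
\[
\gamma_j+\chi(x/r)(\gamma_{j+1}-\gamma_j)
\]
has $1$-jet $(I,0)+O(r)$ and second derivatives $\partial^2q_j+O(\theta)+O(r)$. The constant in $O(\theta)$ depends only on $\chi$ and $n$. So this metric satisfies $\cC$ if we take first $\theta$ and then $r$ small. We perform these $N$ modifications in turn, each inside the region where the previous one produced $\gamma_j$. Each has size $O(r)$ in $C^1$.
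\end{proof}

Lemma \ref{glue} cannot insert $g_1$, whose curvature at the origin is not in $\cC$. The third lemma closes this gap. It provides a perturbation that pushes the curvature into $\cC$ by a fixed amount outside an arbitrarily small ball, and that is invisible to high order at the center. The case $d=4$ will be used in Section 6.

\begin{lemma}\label{push}
Let $P\ne0$ be a homogeneous operator of order $d\in\{2,4\}$ with constant real coefficients. There are a homogeneous polynomial $U_0$ of degree $d$, smooth functions $U_\rho$ and $0\le\kappa_\rho\le1$ for $\rho>0$, and a constant $C$ independent of $\rho$, such that:
\begin{enumerate}
\item[(a)] for each $\rho$, $U_\rho=O(|x|^{d+4})$ at the origin;
\item[(b)] $U_\rho\to U_0$ as $\rho\to0$, smoothly on compact sets not containing the origin;
\item[(c)] $PU_0\ge1$, $PU_\rho\ge\kappa_\rho$, and $|\partial^jU_\rho|\le C|x|^{d-j}\kappa_\rho$ for $0\le j\le d$.
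\end{enumerate}
\end{lemma}

\begin{proof}
For $\sigma\ge0$ let $k(\sigma)=\sigma^2/(1+\sigma)^2$. Then $0\le\sigma k'\le2k$ and $|\sigma k''|\le2k'$. Let $f$ solve $f^{(d/2)}=k$ with vanishing initial data at $0$, and put $U(y)=f(|y|^2)$. Since $k$ is increasing, $|f^{(i)}|\le4\sigma^{d/2-i}k$ for $0\le i\le d$. Hence
\begin{equation}\label{U}
|\partial^jU|\le C|y|^{d-j}k(|y|^2),\qquad0\le j\le d .
\end{equation}
Moreover,
\[
\partial_1^2U=2k+4y_1^2k'\quad(d=2),\qquad
\partial_1^4U=12k+48y_1^2k'+16y_1^4k''\quad(d=4).
\]
In both cases $\partial_1^dU\ge2k$.

Choose linear coordinates $y$ in which the coefficient of $\partial_1^d$ in $P$ is $\pm1$. By rescaling $y_2,y_3,\dots$ we can make all the other coefficients as small as we wish. Then \eqref{U} gives $\pm PU\ge k$. We take
\[
U_\rho=\pm\rho^dU(y/\rho),\qquad \kappa_\rho=k(|y|^2/\rho^2),\qquad U_0=\pm\frac{|y|^d}{(d/2)!}.
\]
Property (a) and the bounds on $U_\rho$ follow. As $\rho\to0$, $k(\sigma/\rho^2)\to1$ boundedly, and smoothly on compact subsets of $(0,\infty)$. This gives (b), and then $PU_0\ge1$.
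\end{proof}

Together, the lemmas produce a metric that degenerates at exactly one point.

\begin{cor}\label{degenerate}
Let $g$ satisfy $\cC$ on a manifold, not necessarily closed, and let $p$ be a point of it. There is a metric $g_*$ that satisfies $\cC$ at every point other than $p$ and such that, in suitable coordinates centered at $p$,
\[
g_*=g_1+O(|x|^6),\qquad F(S[g_*])\ge0\quad\text{near the origin}.
\]
It can be taken equal to $g$ outside any neighborhood of $p$, and arbitrarily close to $g$ in $C^1$.
\end{cor}

\begin{proof}
The function $F\circ\Psi$ is smooth near the $2$-jet of $g_1$ at the origin. At that jet, its derivative with respect to the second order variables is $\phi\circ\cL$. The mean value theorem and Lemma \ref{push}(c) give, for small $s>0$ and small $x$,
\[
F(S[g_1+sU_\rho b])-F(S[g_1])=sPU_\rho+O\big(s(s+|x|)\kappa_\rho\big),
\]
uniformly in $\rho$. We can thus fix $s>0$ and $r_1>0$ so that, for every $\rho$,
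\begin{equation}\label{inside}
F(S[g_1+sU_\rho b])\ge F(S[g_1])\ge\frac\ep2|x|^2\qquad\text{on }B_{r_1}.
\end{equation}
Since $PU_0\ge1$, we may also assume that the normalized metric $g_2=g_1+sU_0b$ has $F(S[g_2](0))>0$. Then $S[g_2](0)\in\cC$.

Because $\cC$ is connected, $O(n)$ permutes its components transitively. So we can choose normal coordinates for $g$ at $p$ in which $S[g](0)$ lies in the same component as $S[g_2](0)$. Lemma \ref{glue} gives a modification $\tilde g$ of $g$ that satisfies $\cC$ everywhere and equals $g_2$ on $B_{2r}$, for some small $r<r_1/2$. Put
\[
g_*=\tilde g+s\,\chi\Big(\frac{x}{2r}\Big)(U_\rho-U_0)\,b .
\]
Outside $B_r$, this metric converges smoothly to $\tilde g$ as $\rho\to0$, so it satisfies $\cC$ there for small $\rho$. On $B_r$ it equals $g_1+sU_\rho b$, and \eqref{inside} and Lemma \ref{push}(a) apply. Finally, $g_*-\tilde g$ has size $O(r)$ in $C^1$.
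\end{proof}

\begin{proofthm}
The argument has three steps. We show that the flow of $g_*$ moves the curvature at $p$ in a direction $V$ with $\phi(V)<0$. We then check that displacing that curvature by about $-\tau V$ gives a metric that satisfies $\cC$; this plays the role of going back a time $\tau$. Last, we adjust the displacement so that the flow returns exactly to $R$.

Let $g_*$ be given by Corollary \ref{degenerate}, with $p$ in the given ball. Let $\zeta$ be a cutoff supported in that ball and in the coordinate chart, equal to one near $p$. For small $E\in\cR$, let $g^E(t)$ be the Ricci flow starting from
\[
g^E=g_*+\zeta q_E,
\]
and put $G(E,t)=S[g^E(t)](0)$. On a closed manifold the Ricci flow depends continuously on its initial metric in the smooth topology. So these flows exist on a common time interval, and $G$ and $\partial_tG$ are continuous for small $E$ and small $t\ge0$. Since $g_*$ is normalized, $G(E,0)=R+E$. Define $V=\partial_tG(0,0)$.

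\emph{The sign of the derivative.} Write $S=S[g_*]$. The Christoffel symbols and the connection forms of our frame vanish at the origin. Hence $\Delta\Rm$ at $p$ differs from $\sum_a\partial_a^2S(0)$ by an element of $\mathfrak{so}(n)\cdot R$. Our frame at $p$ differs from the one used in \eqref{pde} by a time dependent rotation, which contributes another such element. By Lemma \ref{test}(b),
\[
\phi(V)=\sum_a\phi\big(\partial_a^2S(0)\big)+\phi(Q(R)).
\]
The metrics $g_*$ and $g_1$ have the same $4$-jet at the origin, so Lemma \ref{model} gives
\[
2n\ep=\sum_a\partial_a^2(F\circ S)(0)=\sum_a\phi\big(\partial_a^2S(0)\big)+\sum_ad^2F_R(T_a,T_a).
\]
Thus $\phi(V)$ is the left side of \eqref{sign}, and $\phi(V)<0$.

\emph{The initial metrics.} Let $D_\tau\subset\cR$ be the closed ball with center $-\tau V$ and radius $\theta\tau$. We fix $\theta>0$ so small that $\phi(E)\ge\tau|\phi(V)|/2$ on $D_\tau$. Near the origin,
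\[
F(S[g^E])=F(S[g_*])+\phi(E)+O\big(|E|(|x|+|E|)\big).
\]
The first term is nonnegative, and $|E|=O(\tau)$ on $D_\tau$. So there is a ball about $p$, independent of $\tau$, on which $F(S[g^E])>0$ for all small $\tau$ and all $E\in D_\tau$. On the compact complement of this ball, $g_*$ satisfies the open condition $\cC$. Therefore $g^E$ satisfies $\cC$ on all of $M$ whenever $E\in D_\tau$ and $\tau$ is small.

\emph{Reaching the boundary.} Uniformly for $E\in D_\tau$, we have
\[
G(E,\tau)=R+E+\tau V+o(\tau).
\]
For small $\tau$, the continuous map $E\mapsto E+R-G(E,\tau)$ therefore sends $D_\tau$ into itself. By Brouwer's theorem it has a fixed point $E$. The metric $g^E$ satisfies $\cC$, and at time $\tau$ its curvature at $p$ is $G(E,\tau)=R\notin\cC$.

If $\cC$ is convex, we take $E=-\tau V$ instead. Then $G(E,2\tau)=R+\tau V+o(\tau)$, which lies outside $\overline\cC$ by Lemma \ref{test}(c).
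\end{proofthm}

\section{Sectional and Ricci curvature}

Here we collect the consequences of Theorem \ref{main}. Together with Theorem \ref{suff} and Lemma \ref{test}(c), it gives the characterization stated in the introduction.

\begin{thm}
Let $\cC$ be a connected curvature condition, and let $M$ be a closed $n$-manifold with a metric that satisfies it. The following are equivalent:
\begin{enumerate}
\item $\cC$ is preserved on $M$.
\item $\cC$ is preserved on every closed $n$-manifold.
\item $\cC$ is invariant under \eqref{ode} and Bianchi-convex.
\end{enumerate}
If $\cC$ is convex, they are equivalent to invariance under \eqref{ode} alone.
\end{thm}

Lemmas \ref{examples} and \ref{cones} now become statements about the Ricci flow itself.

\begin{cor}
Let $\cC$ be one of the following conditions:
\begin{enumerate}
\item for $n\ge4$, any convex cone other than $\{\scal>0\}$ and $\cR$ that contains the tensors of positive sectional curvature, for instance positive sectional, intermediate Ricci, or Ricci curvature;
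\item $\delta$-pinching, with $0<\delta<1/2$ if $n=4$, and with any $0<\delta<1$ if $n\ge5$;
\item for $n\ge3$, negative sectional curvature.
\end{enumerate}
Every closed $n$-manifold that has a metric satisfying $\cC$ also has one whose curvature leaves $\overline\cC$ in finite time under the Ricci flow.
\end{cor}

One might still hope that some weaker lower bound survives. Bamler, Cabezas-Rivas and Wilking \cite{BCW} proved that lower bounds on the curvature operator and on the volume of unit balls give a uniform lower bound on the curvature operator along the flow, for a uniform time. Because our construction is local, it rules out the analogous statement for sectional curvature.

\begin{thm}
Let $n\ge4$ and $\eta>0$. There are $c>0$, times $t_j\to0^+$, and metrics $g_j$ on $S^n$ with positive sectional curvature, each $(1+\eta)$-bi-Lipschitz to the unit round metric, whose Ricci flows have a sectional curvature at most $-c/t_j$ at time $t_j$.
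\end{thm}

\begin{proof}
Fix $\beta>0$, small in terms of $\eta$. For $\lambda\ge1$ consider, on $0\le r\le\pi$,
\[
h_\lambda=dr^2+f_\lambda(r)^2g_{S^{n-1}},\qquad f_\lambda(r)=(1-\beta)\sin r+\frac\beta\lambda\tanh(\lambda\sin r).
\]
These are smooth metrics on $S^n$, with $(1-\beta)\sin r\le f_\lambda\le\sin r$. They are positively curved, since $-f_\lambda''/f_\lambda\ge1-\beta$ and $(1-(f_\lambda')^2)/f_\lambda^2\ge1$.

Around each pole, the rescaled metrics $\lambda^2h_\lambda$ converge smoothly on compact subsets of $\R^n$ to the positively curved metric
\[
h_\infty=dr^2+\big((1-\beta)r+\beta\tanh r\big)^2g_{S^{n-1}} .
\]
At distance at least one from the poles, their warping functions are bounded below and have bounded derivatives of every positive order. So the curvature of $\lambda^2h_\lambda$ and each of its covariant derivatives are bounded uniformly in $\lambda$.

Let $\cC$ be positive sectional curvature, which is not invariant by Lemma \ref{cones}. Apply Corollary \ref{degenerate} to $h_\infty$, with $p$ the origin and the modification supported in the unit ball. Replace $\lambda^2h_\lambda$ by the resulting metric $g_*$ on that ball, interpolating with a fixed cutoff on the annulus $1\le r\le2$. For large $\lambda$ we obtain metrics on $S^n$ that are positively curved except at $p$, all agree near $p$, and have uniform bounds on the curvature and its derivatives.

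By the standard derivative estimates \cite{H1,Sh}, their flows exist and keep such bounds for a time independent of $\lambda$. By \eqref{pde}, $\partial_t^2\Rm$ is then uniformly bounded. By Lemma \ref{test}(c), $\phi$ is a positive multiple of the sectional curvature of a plane that is flat for $R$. Since $\phi(V)<0$ does not depend on $\lambda$, there are $t_0,c_0>0$, independent of $\lambda$, such that some sectional curvature at $p$ is at most $-2c_0$ at time $t_0$.

As in the proof of Theorem \ref{main}, an arbitrarily small perturbation makes each initial metric positively curved while keeping that curvature below $-c_0$. After multiplying the metrics by $\lambda^{-2}$, we find a sectional curvature below $-c_0\lambda^2$ at time $t_0/\lambda^2$. All the modifications are as small as we wish in $C^0$, relative to the metric, so the bi-Lipschitz bound holds.
\end{proof}

\section{K\"ahler metrics}

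The Ricci flow preserves the K\"ahler property and, by the work of Bando \cite{Ba} and Mok \cite{Mo}, positive bisectional curvature. We show that the holomorphic sectional curvature behaves differently.

Let $\cR_K$ be the space of K\"ahler curvature tensors on $\mathbb C^m$. It is invariant under \eqref{ode}. Its elements correspond bijectively to the real polynomials of bidegree $(2,2)$, through
\[
H_R(z)=\sum R_{i\bar jk\bar l}\,z_i\bar z_jz_k\bar z_l .
\]
The sign of $H_R$ is the sign of the holomorphic sectional curvature.

\begin{thm}\label{kahler}
Let $\cC\subset\cR_K$ be open, convex and $U(m)$-invariant, and suppose that it is not invariant under \eqref{ode}. On a closed complex $m$-manifold, every K\"ahler class that contains a metric satisfying $\cC$ also contains one whose curvature leaves $\overline\cC$ in finite time. For $m\ge2$, this applies both to positive and to negative holomorphic sectional curvature.
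\end{thm}

\begin{proof}
Lemma \ref{test} holds in $\cR_K$ with the same proof, with $\mathfrak u(m)$ in place of $\mathfrak{so}(n)$. It provides $R$, $F$ and $\ep$ satisfying \eqref{sign}, with $T=0$ and $n=2m$. We repeat Section 4, perturbing a local K\"ahler potential $\Phi$ instead of the metric.

Call $\Phi$ normalized if $\Phi=|z|^2+O(|z|^4)$. K\"ahler normal coordinates provide such a potential for the given metric. The metric of a normalized potential is normalized, and the frame of Section 4 is unitary. The curvature $S[\Phi]$ is a smooth function of the $4$-jet of $\Phi$. When the derivatives of orders two and three are those of $|z|^2$, it equals
\[
(\cL\Phi)_{i\bar jk\bar l}=-\partial_i\partial_{\bar j}\partial_k\partial_{\bar l}\Phi .
\]
The quartic $q_E=-H_E/4$ satisfies $\cL q_E=E$. So $P=\phi\circ\cL$ is a nonzero real operator of order four. The steps of the construction are now as follows.
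\begin{enumerate}
\item As in Lemma \ref{model}, $P$ maps homogeneous sextics onto quadratic forms. Adding a sextic to $|z|^2+q_R$, we get $\Phi_1$ with $S[\Phi_1]=R+O(|z|^2)$ and $F(S[\Phi_1])=\ep|z|^2+O(|z|^3)$.

\item Lemma \ref{glue} holds for normalized potentials, with quartic Taylor terms in place of quadratic ones. Each cutoff changes the derivatives of order at most three by $O(r)$, and those of order four by $O(\theta)+O(r)$.

\item We use Lemma \ref{push} with $d=4$. The proof of Corollary \ref{degenerate}, applied to $\Phi_1+sU_\rho$ and $\Phi_1+sU_0$, gives a K\"ahler metric that satisfies $\cC$ away from $p$. Near $p$ it has a potential $\Phi_*=\Phi_1+O(|z|^8)$ with $F(S[\Phi_*])\ge0$.

\item The proof of Theorem \ref{main} applies unchanged to the metrics with potentials $\Phi_*+\zeta q_E$.
\end{enumerate}
Every modification adds $i\partial\bar\partial$ of a compactly supported function to the K\"ahler form, so the class does not change. This proves the first assertion.

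For the second, recall from \cite{Ba,Mo} that, up to a positive constant factor,
\[
Q(R)_{1\bar11\bar1}=2\sum_{p,q}|R_{1\bar1p\bar q}|^2-\sum_{p,q}|R_{1\bar p1\bar q}|^2 .
\]
The tensor with $H_R=(z_1\bar z_2+\bar z_1z_2)^2\ge0$ has $R_{1\bar11\bar1}=0$, $R_{1\bar12\bar2}=1/2$ and $R_{1\bar21\bar2}=1$. The right side equals $-1/2$, so the cone $\{H_R\ge0\}$ is not invariant. The tensor with $H_R=-4|z_1z_2|^2\le0$ has $R_{1\bar11\bar1}=0$ and $R_{1\bar12\bar2}=-1$. The right side equals $2$, so the cone $\{H_R\le0\}$ is not invariant either. Hence neither of their interiors is invariant.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCW} R. H. Bamler, E. Cabezas-Rivas and B. Wilking. The Ricci flow under almost non-negative curvature conditions. \emph{Invent. Math.} 217, 2019.

\bibitem{Ba} S. Bando. On the classification of three-dimensional compact Kaehler manifolds of nonnegative bisectional curvature. \emph{J. Differential Geom.} 19, 1984.

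\bibitem{BH} C. B\"ar and B. Hanke. Local flexibility for open partial differential relations. \emph{Comm. Pure Appl. Math.} 75, 2022.

\bibitem{Be} S. F. Beitz. \emph{Bianchi-convexity and applications to Ricci flow}. PhD thesis, Universit\"at M\"unster, 2018.

\bibitem{BK1} R. G. Bettiol and A. M. Krishnan. Four-dimensional cohomogeneity one Ricci flow and nonnegative sectional curvature. \emph{Comm. Anal. Geom.} 27, 2019.

\bibitem{BK2} R. G. Bettiol and A. M. Krishnan. Ricci flow does not preserve positive sectional curvature in dimension four. \emph{Calc. Var. Partial Differential Equations} 62, 2023.

\bibitem{BW1} C. B\"ohm and B. Wilking. Nonnegatively curved manifolds with finite fundamental groups admit metrics with positive Ricci curvature. \emph{Geom. Funct. Anal.} 17, 2007.

\bibitem{BW2} C. B\"ohm and B. Wilking. Manifolds with positive curvature operators are space forms. \emph{Ann. of Math.} 167, 2008.

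\bibitem{Bo} J.-M. Bony. Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es. \emph{Ann. Inst. Fourier} 19, 1969.

\bibitem{Br} S. Brendle. \emph{Ricci flow and the sphere theorem}. American Mathematical Society, 2010.

\bibitem{BS} S. Brendle and R. Schoen. Manifolds with $1/4$-pinched curvature are space forms. \emph{J. Amer. Math. Soc.} 22, 2009.

\bibitem{CCGM} A. Castro, D. C\'ordoba, J. G\'omez-Serrano and A. Mart\'in Zamora. Remarks on geometric properties of SQG sharp fronts and $\alpha$-patches. arXiv:1401.5376, 2014.

\bibitem{CW} M.-W. Cheung and N. R. Wallach. Ricci flow and curvature on the variety of flags on the two dimensional projective space over the complexes, quaternions and octonions. \emph{Proc. Amer. Math. Soc.} 143, 2015.

\bibitem{CCS} K. N. Chueh, C. C. Conley and J. A. Smoller. Positively invariant regions for systems of nonlinear diffusion equations. \emph{Indiana Univ. Math. J.} 26, 1977.

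\bibitem{Ev} L. C. Evans. A strong maximum principle for parabolic systems in a convex set with arbitrary boundary. \emph{Proc. Amer. Math. Soc.} 138, 2010.

\bibitem{GZ} D. Gonz\'alez-\'Alvaro and M. Zarei. Positive sectional curvature is not preserved under the Ricci flow in dimensions seven and thirteen. Preprint.

\bibitem{Gr} M. Gromov. \emph{Partial differential relations}. Springer, 1986.

\bibitem{H1} R. S. Hamilton. Three-manifolds with positive Ricci curvature. \emph{J. Differential Geom.} 17, 1982.

\bibitem{H2} R. S. Hamilton. Four-manifolds with positive curvature operator. \emph{J. Differential Geom.} 24, 1986.

\bibitem{Kn} D. Knopf. Positivity of Ricci curvature under the K\"ahler--Ricci flow. \emph{Commun. Contemp. Math.} 8, 2006.

\bibitem{Ma} D. M\'aximo. Non-negative Ricci curvature on closed manifolds under Ricci flow. \emph{Proc. Amer. Math. Soc.} 139, 2011.

\bibitem{Mo} N. Mok. The uniformization theorem for compact K\"ahler manifolds of nonnegative holomorphic bisectional curvature. \emph{J. Differential Geom.} 27, 1988.

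\bibitem{Ng} H. T. Nguyen. Isotropic curvature and the Ricci flow. \emph{Int. Math. Res. Not.}, 2010.

\bibitem{Ni} L. Ni. Ricci flow and nonnegativity of sectional curvature. \emph{Math. Res. Lett.} 11, 2004.

\bibitem{RS} T. Richard and H. Seshadri. Noncoercive Ricci flow invariant curvature cones. \emph{Proc. Amer. Math. Soc.} 143, 2015.

\bibitem{Sh} W.-X. Shi. Deforming the metric on complete Riemannian manifolds. \emph{J. Differential Geom.} 30, 1989.

\bibitem{Wi} B. Wilking. A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities. \emph{J. Reine Angew. Math.} 679, 2013.

\end{thebibliography}

\end{document}
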